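\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\usepackage[margin=3.2cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\RR}{\mathbf{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\mL}{\mathcal{L}}
\newcommand{\mF}{\mathcal{F}}
\newcommand{\mG}{\mathcal{G}}
\newcommand{\mX}{\mathcal{X}}
\newcommand{\ve}{\varepsilon}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\ou}{\overline{u}}
\newcommand{\oH}{\overline{H}}
\newcommand{\tZ}{\widetilde{Z}}
\newcommand{\tY}{\widetilde{Y}}
\newcommand{\tPhi}{\widetilde{\Phi}}

\begin{document}

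\title{Critical point and scaling limit of the KPZ equation with a wall}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We consider reaction-diffusion equations on the whole space with linear multiplicative noise, whose logarithm is a KPZ interface pushed against a wall. In every dimension, we prove that a non-zero stationary state exists if and only if the Lyapunov exponent at zero is positive, and that the transition is continuous. In dimension one with space-time white noise we identify the scaling limit at the transition: it is a max-min functional of the directed landscape and does not depend on the shape of the wall. This establishes the height and correlation exponents predicted for the multiplicative noise universality class of Grinstein, Mu\~noz and Tu. The proof compares the solution with a cut-off linear flow and uses small negative moments as a Lyapunov functional, uniformly up to the critical point.
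\end{abstract}

\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

We are concerned with non-negative solutions to the It\^o equation
\begin{equation}\label{e:main}
\mathrm{d}u=\tfrac12\Delta u\ud t+\big(a-g(u)\big)\,u\ud t+u\ud W_t\;,\qquad x\in\RR^d\;.
\end{equation}
Here $a\in\RR$ is a growth rate, $g$ is non-decreasing with $g(0)=0$, and the noise is white in time, see Assumption~\ref{a:main}. The examples to keep in mind are $g(u)=u$ (Fisher--KPP) and $g(u)=u^2$ (Allen--Cahn). The function $u\equiv0$ is a solution, and we ask how it loses stability as $a$ grows. For $d=1$ and space-time white noise, $h=\log u$ is the Cole--Hopf solution to
\[
\partial_th=\tfrac12\partial_x^2h+\tfrac12(\partial_xh)^2+a-g(e^h)+\dot W\;,
\]
the KPZ equation with a soft wall near height zero. For small $a$ the interface escapes to $-\infty$, and for large $a$ it stays bound to the wall.

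Grinstein, Mu\~noz and Tu \cite{GMT,TGM} argued that this transition defines a universality class of its own, now called the multiplicative noise class (also MN1, or bKPZ$-$). It describes non-equilibrium wetting \cite{HLMP} and the synchronisation of extended chaotic systems \cite{PK}. Scaling arguments and simulations predict the following, see \cite{BHO} and the review \cite{Bar}.
\begin{enumerate}
\item The transition is continuous, and takes place at the value $a_c$ at which the Lyapunov exponent of the linearised equation vanishes.
\item If $d=1$ and $\delta=a-a_c\downarrow0$, then the distance from the wall, the correlation length and the correlation time diverge as $\delta^{-1/2}$, $\delta^{-1}$ and $\delta^{-3/2}$. At $a=a_c$ the distance from the wall grows as $t^{1/3}$.
\end{enumerate}
To our knowledge neither prediction has been proved for \eqref{e:main}, and no scaling limit has been identified.

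We prove both. Theorem~\ref{t:crit} gives the first one in every dimension, including extinction at $a=a_c$. The second follows from our main result, Theorem~\ref{t:main}. For space-time white noise one has $a_c=1/24$, and we show that the maximal stationary solution $\ou$ satisfies
\begin{equation}\label{e:intro}
\sqrt{2\delta}\,\log\ou\Big(\frac{t}{\sqrt{2\delta^3}},\frac x\delta\Big)\ \longrightarrow\ \sup_{\gamma(t)=x}\ \inf_{r\leqslant t}\ \big\{\ell(\gamma;r,t)+t-r\big\}\;,\qquad\delta\downarrow0\;,
\end{equation}
in finite-dimensional distributions. The supremum is over continuous paths $\gamma\colon(-\infty,t]\to\RR$, and $\ell(\gamma;r,t)$ is the length of $\gamma|_{[r,t]}$ in the directed landscape of Dauvergne, Ortmann and Vir\'ag \cite{DOV}. The wall enters through the infimum: a path retains only the weight that it has collected since the wall last stopped it. Without the space variable, this is Loynes' formula for a stationary queue \cite{Loy}. We also obtain the limit of the initial value problem throughout the critical window.

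Our approach builds on an idea of Blessing and Rosati \cite{BR}. On the torus, they show that a positive Lyapunov exponent makes small negative moments of the linear flow contract, and they transfer this to the nonlinear equation through a linear evolution that is repeatedly cut off. Their contraction comes from a corrector, and hence from a spectral gap for the projective process, which is not available on $\RR^d$. We instead split the linear flow into a radial and a projective part \emph{backwards} from the point of observation. The projective part is then independent of the profile on which it acts, and Jensen's inequality removes it. We also let the cut-off level depend on the future of the noise, which replaces their stopping times.

The resulting estimate remains sharp near $a_c$: it controls negative moments of order $\sqrt\delta$ with a relaxation time of order $\delta^{-3/2}$. This is what allows us to exchange the limits $t\to\infty$ and $\delta\downarrow0$. Moreover, on the KPZ scale the cut-off process approximates the solution from above as well as from below. Formula \eqref{e:intro} is its limit.

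Two questions are left open. We show that the density $\EE[g(\ou)]$ lies between $c\delta^C$ and $\delta$, but we do not determine its exponent, whose numerical value is about $1.78$ and for which no exact derivation is known \cite{Bar}. We also do not address uniqueness of the non-zero stationary state at fixed $a$.

\subsubsection*{Literature}
On the torus, non-trivial invariant measures for equations like \eqref{e:main} were constructed by Khoshnevisan, Kim, Mueller and Shiu \cite{KKMS} for weak noise. The whole unstable regime was covered in \cite{BR} for smooth noise, and F\"oldes and Stacy \cite{FS} gave a persistence criterion that includes space-time white noise. Several of these results allow for nonlinear noise coefficients, which we do not. On the whole space, invariant measures have recently been studied under dissipativity conditions by Shang, Zhai and Zhang \cite{SZZ} and by Ashkarian and Tindel \cite{AT}, and fronts were studied by Noble \cite{Nob}.

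The closest precedent for Theorem~\ref{t:crit} concerns branching random walks in a space-time random environment. There Comets and Yoshida \cite{CY} showed that the polymer free energy decides survival, and Garet and Marchand \cite{GM} proved extinction at criticality by a block construction. Our argument at the critical point is different, and gives a quantitative bound.

For Theorem~\ref{t:main} we rely on two deep results on the KPZ equation \emph{without} a wall: the tail bounds of Corwin and Ghosal \cite{CG1,CG2}, and Wu's convergence to the directed landscape \cite{Wu}. The constant $1/24$ is the one in the exact solution of Amir, Corwin and Quastel \cite{ACQ}.

\subsection*{Structure of the paper}
Section~\ref{s:main} contains the setting and the results. In Section~\ref{s:lyap} we prove the negative moment estimates and Theorem~\ref{t:crit}. Section~\ref{s:lin} introduces the cut-off process and proves Theorem~\ref{t:main}. The last two sections supply the technical tools: Section~\ref{s:dl} studies the limiting variational problem, and Section~\ref{s:flows} contains the construction of the flow and the linear estimates. They use none of the results proved earlier.

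\subsection*{Notation}
We set $I=[0,1]^d$ and $\langle\varphi,\psi\rangle=\int\varphi\psi\ud x$, and write $p_t$ for the kernel of $e^{t\Delta/2}$. We use $u_t(x)$ and $u(t,x)$ interchangeably. The set of Borel functions $\RR^d\to[0,\infty)$ of at most polynomial growth is denoted by $\mX$, and $\mF_t$ is generated by the noise on $(-\infty,t]$. Constants $c,C\in(0,\infty)$ may change from line to line, and may depend on $g$ and on the law of the noise.

\section{Setting and main results}\label{s:main}

The following hypotheses are in force throughout.

\begin{assumption}\label{a:main}~
\begin{enumerate}
\item \textbf{(Wall)} The function $g\colon[0,\infty)\to[0,\infty)$ is non-decreasing, $f(v)=vg(v)$ is locally Lipschitz, and for some $0<\alpha\leqslant\alpha'$
\[
c\min\{v^\alpha,v^{\alpha'}\}\leqslant g(v)\leqslant C\max\{v^\alpha,v^{\alpha'}\}\;.
\]
\item \textbf{(Noise)} Either $d=1$ and $\dot W$ is space-time white noise (the \emph{white case}), or $d\geqslant1$ and $\dot W$ is the spatial convolution of space-time white noise with a function in $C_c^\infty(\RR^d)$.
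\end{enumerate}
\end{assumption}

Let $Z(s,y;t,x)$, $s<t$, be the Green's function of $\mathrm{d}v=\frac12\Delta v\ud t+v\ud W$, whose properties are recalled in Lemma~\ref{l:green}. The linearisation of \eqref{e:main} at zero has the flow
\[
\Phi_{s,t}[\varphi](x)=e^{a(t-s)}\int Z(s,y;t,x)\varphi(y)\ud y\;,\qquad\Phi_{s,s}[\varphi]=\varphi\;.
\]
We read \eqref{e:main}, started from $\varphi$ at time $s$, in its variation of constants form
\begin{equation}\label{e:duh}
u_t+\int_s^t\Phi_{r,t}[f(u_r)]\ud r=\Phi_{s,t}[\varphi]\;,\qquad t\geqslant s\;.
\end{equation}
For bounded deterministic $\varphi$, the stochastic Fubini theorem turns \eqref{e:duh} into the usual mild formulation. The advantage of \eqref{e:duh} is that it makes sense pathwise, also for $\varphi$ that is not adapted. The next lemma is proved in Section~\ref{s:constr}.

\begin{lemma}\label{l:flow}
Outside a single null set, \eqref{e:duh} has a unique non-negative solution $u_t=\Psi_{s,t}[\varphi]\in\mX$ for all $s\in\RR$ and $\varphi\in\mX$. It is a measurable function of $\varphi$ and of $Z$ restricted to times in $[s,t]$, and $\Psi_{r,t}\circ\Psi_{s,r}=\Psi_{s,t}$. In addition:
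\begin{enumerate}
\item \textbf{(Comparison)} $\Psi_{s,t}[\varphi]$ is non-decreasing in $\varphi$ and in $a$, and $\Psi_{s,t}[\varphi]\leqslant\Phi_{s,t}[\varphi]$.
\item \textbf{(Linearisation)} If $\|\Phi_{s,r}[\varphi]\|_\infty\leqslant m$ for all $r\in[s,t]$, then
\begin{equation}\label{e:lin}
\Psi_{s,t}[\varphi]\geqslant e^{-g(m)(t-s)}\,\Phi_{s,t}[\varphi]\;.
\end{equation}
\item \textbf{(Maximal solution)} For $t\geqslant s+2$ the process $U_{s,t}=\sup_{\varphi\in\mX}\Psi_{s,t}[\varphi]$ solves the equation and satisfies
\begin{equation}\label{e:down}
\EE\Big[\sup_{x\in I}U_{s,t}(x)\Big]\leqslant C\;,
\end{equation}
uniformly over $a$ bounded from above. As $s\downarrow-\infty$, it decreases to an adapted solution $(\ou_t)_{t\in\RR}$ whose law is invariant under space-time translations.
\end{enumerate}
\end{lemma}

When we speak of a solution $u$, we always assume that it is adapted. For $s<t$, $x\in\RR^d$ and a set $B\subseteq\RR^d$ of positive measure we decompose
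\begin{equation}\label{e:polar}
\Phi_{s,t}[1_B\varphi](x)=R\,\langle\pi,\varphi\rangle\;,\qquad R=\Phi_{s,t}[1_B](x)\;,\qquad\pi(y)=\frac{1_B(y)Z(s,y;t,x)}{\int_BZ(s,z;t,x)\ud z}\;.
\end{equation}
The radial part $R$ and the probability density $\pi$ are jointly independent of $\mF_s$.

\begin{lemma}\label{l:lyap}
There exists $a_c\in[0,\infty)$ such that
\[
\lim_{t\to\infty}\frac1t\,\EE\log\Phi_{0,t}[1](0)=\sup_{t>0}\frac1t\,\EE\log\Phi_{0,t}[1](0)=a-a_c\;.
\]
In the white case $a_c=1/24$.
\end{lemma}

\begin{proof}
By \eqref{e:polar} with $B=\RR^d$ we have $\Phi_{0,s+t}[1](0)=R\langle\pi,\Phi_{0,s}[1]\rangle$. Jensen's inequality and independence show that $t\mapsto\EE\log\Phi_{0,t}[1](0)$ is superadditive. It is at most $at$, and locally bounded from below by Lemma~\ref{l:green}, so Fekete's lemma applies. In the white case with $a=1/24$, the first two bounds of Lemma~\ref{l:frac} give $|\EE\log\Phi_{0,t}[1](0)|\leqslant Ct^{1/3}$ for large $t$.
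\end{proof}

Our first result says that the sign of this Lyapunov exponent decides the phase.

\begin{theorem}\label{t:crit}
Under Assumption~\ref{a:main} the following hold.
\begin{enumerate}
\item If $a>a_c$, there exist $\eta,\zeta,C>0$, depending on $a$, such that for all $u_0\in\mX$ and $t\geqslant0$
\begin{equation}\label{e:neg}
\sup_x\EE\big[u(t,x)^{-\eta}\big]\leqslant Ce^{-\zeta t}\big(\inf u_0\big)^{-\eta}+C\;.
\end{equation}
Moreover $\EE[\ou(0,0)^{-\eta}]<\infty$ and $0<\EE[g(\ou(0,0))]\leqslant a-a_c$.
\item If $a\leqslant a_c$, then $\ou=0$, and $\EE[u(t,x)]\to0$ as $t\to\infty$, uniformly in $x$ and $u_0\in\mX$.
\end{enumerate}
\end{theorem}

To describe the transition in the white case, let $\mL(s,y;t,x)$, $s<t$, be the directed landscape (see Section~\ref{s:dl}). For $b\in\RR$ set $\mL^b(s,y;t,x)=\mL(s,y;t,x)+b(t-s)$. The length of a continuous path $\gamma$ is
\[
\ell^b(\gamma;s,t)=\inf_{s=r_0<\dots<r_k=t}\ \sum_{j=0}^{k-1}\mL^b\big(r_j,\gamma(r_j);r_{j+1},\gamma(r_{j+1})\big)\;,\qquad\ell^b(\gamma;t,t)=0\;.
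\]
A \emph{profile} is an upper semicontinuous function $h\colon\RR\to[-\infty,0]$ that is not identically $-\infty$. For a profile $h$ we define
\begin{align}
H^b_{s,t}[h](x)&=\sup_{\gamma(t)=x}\min\Big\{h(\gamma(s))+\ell^b(\gamma;s,t)\,,\ \inf_{s\leqslant r\leqslant t}\ell^b(\gamma;r,t)\Big\}\;,\label{e:H}\\
\oH(t,x)&=\sup_{\gamma(t)=x}\ \inf_{r\leqslant t}\ \ell^1(\gamma;r,t)\;,\notag
\end{align}
where $\gamma$ ranges over continuous paths on $[s,t]$ and on $(-\infty,t]$ respectively. Finally, for a large parameter $N$ we set
\begin{equation}\label{e:scale}
a=\frac1{24}+\delta\;,\qquad\delta=\frac b{2N^2}\;,\qquad h_N(t,x)=\frac1N\log u(2N^3t,2N^2x)\;.
\end{equation}

\begin{theorem}\label{t:main}
In the white case, the following limits hold in finite-dimensional distributions as $N\to\infty$.
\begin{enumerate}
\item \textbf{(Critical window)} Let $b\in\RR$, and let $u$ start at time zero from deterministic data $u_0^N$ with $\sup_N\|u_0^N\|_\infty<\infty$. Suppose that
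\[
\mu_N(y)=\frac1N\log\int_0^1\big(u_0^N(2N^2y+z)\wedge1\big)\ud z
\]
converges to a profile $h$ in the following sense: for every $y$, we have $\limsup\mu_N(y_N)\leqslant h(y)$ for all $y_N\to y$, and $\mu_N(y_N)\to h(y)$ for some $y_N\to y$. Then $h_N(t,x)\to H^b_{0,t}[h](x)$ on $(0,\infty)\times\RR$.
\item \textbf{(Stationary state)} If $b=1$ and $u=\ou$, then $h_N\to\oH$ on $\RR^2$.
\end{enumerate}
\end{theorem}

The second statement is \eqref{e:intro}. In the first one, a positive constant initial condition gives $h\equiv0$. A fixed bounded, compactly supported one of positive mass gives $h(0)=0$ and $h=-\infty$ elsewhere. The limits are non-degenerate, so we can read off the exponents.

\begin{corollary}\label{c:exp}
In the white case there exist $c_1,\dots,c_4\in(0,\infty)$, independent of $g$, such that the following hold.
\begin{enumerate}
\item As $\delta=a-1/24\downarrow0$,
\[
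\EE\log\ou(0,0)\sim-c_1\delta^{-1/2}\;,\qquad\operatorname{Var}\log\ou(0,0)\sim c_2\delta^{-1}\;,\qquad c\delta^C\leqslant\EE[g(\ou(0,0))]\leqslant\delta\;.
\]
\item If $a=1/24$ and $u_0\equiv1$, then as $t\to\infty$
\[
\EE\log u(t,0)\sim-c_3t^{1/3}\;,\qquad\operatorname{Var}\log u(t,0)\sim c_4t^{2/3}\;,\qquad\EE[g(u(t,0))]\leqslant Ct^{-2/3}\;.
\]
\end{enumerate}
\end{corollary}

\begin{remark}
The field $\oH$ is a translation covariant function of $\mL$. It is therefore continuous in probability, and it inherits the mixing of $\mL$ under translations \cite{BuSS}. Its correlations thus neither vanish at short range nor persist at long range. In this sense $\delta^{-1}$ and $\delta^{-3/2}$ are the correlation length and time.
\end{remark}

\section{The Lyapunov functional in infinite volume}\label{s:lyap}

The functional that we track is $V(t)=\sup_x\EE[u(t,x)^{-\eta}]$. We first estimate its change over one time step. Choosing the step appropriately then yields \eqref{e:neg}, as well as a version of it that is uniform near $a_c$. For bounded $B$ we write
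\[
Y_B(s,t)=\sup_{s\leqslant r\leqslant t}\|\Phi_{s,r}[1_B]\|_\infty\geqslant1\;.
\]

\subsection{The one-step estimate}

\begin{lemma}\label{l:step}
Let $u$ be a solution on $[s,s+T]$, let $B$ be bounded and of positive measure, and let $m,\eta>0$. With $R=\Phi_{s,s+T}[1_B](x)$ and $Y=Y_B(s,s+T)$,
\[
\EE\big[u(s+T,x)^{-\eta}\big]\leqslant e^{\eta g(m)T}\Big(\EE[R^{-\eta}]\,\sup_{y\in B}\EE\big[u(s,y)^{-\eta}\big]+m^{-\eta}\,\EE\big[(Y/R)^\eta\big]\Big)\;.
\]
\end{lemma}

\begin{proof}
The cut-off profile $\varphi=1_B\min\{u_s,m/Y\}$ lies below $u_s$, and $\Phi_{s,r}[\varphi]\leqslant m$ for $r\in[s,s+T]$. By comparison, \eqref{e:lin} and \eqref{e:polar}, we get $u(s+T,x)\geqslant e^{-g(m)T}R\langle\pi,\varphi\rangle$. Since $v\mapsto v^{-\eta}$ is convex,
\[
u(s+T,x)^{-\eta}\leqslant e^{\eta g(m)T}R^{-\eta}\big(\langle\pi,u_s^{-\eta}\rangle+(Y/m)^\eta\big)\;.
\]
We take expectations and use that $(R,\pi)$ is independent of $u_s$.
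\end{proof}

\subsection{The critical point}

The same decomposition shows that the wall cannot absorb more than the linear flow produces. For the equation without a space variable, the next bound reduces to the familiar identity $\EE[g(\ou)]=a-a_c$.

\begin{proposition}\label{p:flux}
Let $u$ be a solution on $[0,t]$ whose law is invariant under spatial translations, with $\EE[u(0,0)]<\infty$ and $\EE|\log u(t,0)|<\infty$. Then
\[
\int_0^t\EE[g(u(r,0))]\ud r\leqslant(a-a_c)t+\log\EE[u(0,0)]-\EE\log u(t,0)\;.
\]
\end{proposition}

\begin{proof}
Write $A(r)=\Phi_{r,t}[u_r](0)=R_r\langle\pi_r,u_r\rangle$, as in \eqref{e:polar} with $B=\RR^d$. Applying $\Phi_{r,t}$ to \eqref{e:duh} at time $r$ shows that $A$ is absolutely continuous on $[0,t]$, with $A'(r)=-R_r\langle\pi_r,f(u_r)\rangle$. In particular $A\geqslant A(t)=u(t,0)>0$. As $g$ is non-decreasing, $u_r$ and $g(u_r)$ have non-negative covariance under the probability density $\pi_r$. Hence
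\[
\log A(0)-\log u(t,0)=\int_0^t\frac{\langle\pi_r,u_r\,g(u_r)\rangle}{\langle\pi_r,u_r\rangle}\ud r\geqslant\int_0^t\langle\pi_r,g(u_r)\rangle\ud r\;.
\]
Since $\pi_r$ is independent of $u_r$, we have $\EE\langle\pi_r,g(u_r)\rangle=\EE[g(u(r,0))]$. For the same reason, and by Lemma~\ref{l:lyap},
\[
\EE\log A(0)\leqslant\EE\log R_0+\log\EE\langle\pi_0,u_0\rangle\leqslant(a-a_c)t+\log\EE[u(0,0)]\;.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:crit}]
Let $a>a_c$. By Lemma~\ref{l:lyap} and monotone convergence, there are $T>0$ and a ball $B$ centred at the origin such that $R=\Phi_{0,T}[1_B](0)$ satisfies $\EE\log R>0$. Fix $m>0$ with $g(m)T<\EE\log R$. By Lemma~\ref{l:green} and Jensen's inequality, the negative moments of $\Phi_{0,t}[1_B](0)$ are bounded over $t\leqslant T$. By \eqref{e:sup}, $Y_B(0,T)\geqslant R$ has all positive moments.

The function $\eta\mapsto\vartheta=e^{\eta g(m)T}\EE[R^{-\eta}]$ equals one at $\eta=0$ and has a negative derivative there. We fix $\eta>0$ with $\vartheta<1$. Lemma~\ref{l:step}, applied with the set $x+B$, gives
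\[
V(s+T)\leqslant\vartheta V(s)+C\;,\qquad V(s+t)\leqslant CV(s)+C\quad\text{for }t\in[0,T]\;.
\]
Iterating proves \eqref{e:neg}. Since $U_{s,0}\geqslant\Psi_{s,0}[1]$, monotone convergence gives $\EE[\ou(0,0)^{-\eta}]<\infty$. Thus $\EE[g(\ou(0,0))]>0$ and, using also \eqref{e:down}, $\log\ou(0,0)$ is integrable. We apply Proposition~\ref{p:flux} to $\ou$, divide by $t$ and let $t\to\infty$. This gives $\EE[g(\ou(0,0))]\leqslant a-a_c$.

Now let $a\leqslant a_c$. As $\ou$ is non-decreasing in $a$, we have $\EE[g(\ou(0,0))]\leqslant a'-a_c$ for every $a'>a_c$. Since $g>0$ on $(0,\infty)$, it follows that $\ou=0$. Finally $\EE[u(t,x)]\leqslant\EE[U_{-t,0}(0)]$, which tends to $\EE[\ou(0,0)]=0$ by \eqref{e:down} and dominated convergence.
\end{proof}

\subsection{Uniform bounds near the critical point}

In the white case the logarithm of the linear flow has a drift $\delta T$ and fluctuations of order $T^{1/3}$. We take a step just long enough for the drift to dominate.

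\begin{proposition}\label{p:unif}
In the white case there exist $c,C>0$ such that:
\begin{enumerate}
\item for $\delta=a-1/24\in(0,1]$ we have $\EE[\ou(0,0)^{-c\sqrt\delta}]\leqslant C$;
\item for $a=1/24$, $u_0\equiv1$ and $t\geqslant C$ we have $\EE[u(t,0)^{-t^{-1/3}}]\leqslant C$.
\end{enumerate}
\end{proposition}

\begin{proof}
Let $\delta\geqslant0$, let $T\geqslant T_0(3)$ be as in Lemma~\ref{l:frac}, and set $\eta=T^{-1/3}$. We apply Lemma~\ref{l:step} with $B=[x,x+1]$ and $m=T^{-1/\alpha}$, so that $g(m)T\leqslant C$ and $m^{-\eta}\leqslant C$. If a tilde denotes the quantities for $a=1/24$, then $R=e^{\delta T}\widetilde R$ and $Y\leqslant e^{\delta T}\tY$. Lemma~\ref{l:frac} with $q=3$ and the Cauchy--Schwarz inequality give
\[
V(s+T)\leqslant C_0\,e^{-\delta T^{2/3}}\,V(s)+C_0\;,
\]
with $C_0$ independent of $\delta$ and $T$. The second claim is the case $\delta=s=0$ and $T=t$. For the first, take $T=T_1\delta^{-3/2}$, where $T_1\geqslant T_0(3)$ satisfies $C_0\exp(-T_1^{2/3})\leqslant1/2$. For $u_0\equiv1$ we obtain $V(kT)\leqslant2^{-k}+2C_0$. We conclude by monotone convergence, since $U_{-kT,0}\geqslant\Psi_{-kT,0}[1]$.
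\end{proof}

\section{Proof of the scaling limit: the cut-off process}\label{s:lin}

In this section we work in the white case, with the scaling \eqref{e:scale}. Set $\tZ(s,y;t,x)=e^{(t-s)/24}Z(s,y;t,x)$ and
\[
\mL_N^b(s,y;t,x)=\frac1N\log\tZ(2N^3s,2N^2y;2N^3t,2N^2x)+b(t-s)\;.
\]
Then $\exp(N\mL_N^b)$ is the kernel of $\Phi$ at the rescaled points. We use the following result, which is \cite[Theorem 1.6]{Wu} with $T=2N^3$.

\begin{theorem}[Wu]\label{t:wu}
As $N\to\infty$, $\mL_N^b$ converges in law to $\mL^b$, in the topology of uniform convergence on compact subsets of $\{(s,y;t,x)\colon s<t\}$.
\end{theorem}

This convergence gives no information on short time intervals, whereas the wall acts at all times. We therefore compare $u$ with a process on which the wall acts only finitely often.

\subsection{Reduction to a discrete variational problem}

\begin{definition}[Cut-off process]\label{d:cut}
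Fix $s<t$, $x\in\RR$, an integer $n\geqslant1$ and $K\geqslant|x|\vee1$. Set
\[
\tau=\frac{t-s}n\;,\quad t_k=s+k\tau\;,\quad T_k=2N^3t_k\;,\quad X=2N^2x\;,\quad B=[-2N^2K,2N^2K+1]\;.
\]
Given a solution $u$ on $[T_0,T_n]$, define
\[
w_0=1_B\,(u_{T_0}\wedge1)\;,\qquad w_{k+1}=1_B\,\big(\Phi_{T_k,T_{k+1}}[w_k]\wedge1\big)\;,
\]
and let $\mu_N(y)=N^{-1}\log\int_0^1(u(T_0,2N^2y+z)\wedge1)\ud z\leqslant0$.
\end{definition}

The counterpart of $w_n(X)$ on the logarithmic scale is defined as follows. A \emph{chain} is a sequence $x_0,\dots,x_n\in[-K,K]$ with $x_n=x$. For a continuous function $F$ of two space-time points and $h\colon\RR\to[-\infty,0]$, let
\begin{equation}\label{e:Lambda}
\Lambda^{n,K}[F,h]=\sup_{\text{chains}}\min\{h(x_0)+S_0,S_1,\dots,S_n\}\;,\qquad S_k=\sum_{j=k}^{n-1}F(t_j,x_j;t_{j+1},x_{j+1})\;,
\end{equation}
where $S_n=0$. We abbreviate $\Lambda_N^{n,K}=\Lambda^{n,K}[\mL_N^b,\mu_N]$.

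\begin{proposition}\label{p:approx}
Let $u=u^N$ be solutions on $[T_0,T_n]$ such that $\EE[\sup_{z\in y+I}u(T_0,z)]$ is bounded uniformly in $y$ and $N$. Then for every $\ve,A>0$:
\begin{align}
\lim_{n\to\infty}\limsup_{N\to\infty}\PP\big(h_N(t,x)<\Lambda_N^{n,K}-\ve\big)&=0\qquad\text{for every }K\;,\label{e:low}\\
\lim_{K\to\infty}\limsup_{N\to\infty}\PP\big(h_N(t,x)>\max\{\Lambda_N^{n,K},-A\}+\ve\big)&=0\qquad\text{for every }n\;.\label{e:up}
\end{align}
\end{proposition}

We postpone the proof to the next subsection, and first deduce the main theorem with the help of the results of Section~\ref{s:dl}.

\begin{proof}[Proof of Theorem~\ref{t:main}]
Fix a sequence $N\to\infty$. By Skorokhod's representation theorem we may assume that $\mL_N^b\to\mL^b$ almost surely. This is legitimate because, by Lemma~\ref{l:flow}, $h_N$ is a measurable function of $\mL_N^b$. It then suffices to prove convergence in probability at each fixed $(t,x)$.

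\emph{The critical window.} Take $s=0$ and write $H=H^b_{0,t}[h](x)$. The set of chains is compact, so the assumption on $\mu_N$ implies that almost surely
\begin{equation}\label{e:hypo}
\limsup_{N\to\infty}\Lambda_N^{n,K}\leqslant\Lambda^{n,K}[\mL^b,h]\leqslant\liminf_{N\to\infty}\Lambda_N^{n,K+1}\;.
\end{equation}
Let $K_0$ and $\ve_n$ be the random variables of Lemma~\ref{l:disc}. By that lemma and \eqref{e:hypo},
\[
\limsup_N\PP\big(h_N(t,x)<H-2\ve\big)\leqslant\limsup_N\PP\big(h_N(t,x)<\Lambda_N^{n,K+1}-\ve\big)+\PP(K_0>K)\;.
\]
By \eqref{e:low}, the right-hand side vanishes when $n\to\infty$ and then $K\to\infty$. In the same way,
\begin{align*}
\limsup_N\PP\big(h_N(t,x)>H+3\ve\big)\leqslant{}&\limsup_N\PP\big(h_N(t,x)>\max\{\Lambda_N^{n,K},-A\}+\ve\big)\\
&+\PP(\ve_n>\ve)+\PP(H<-A)\;.
\end{align*}
By \eqref{e:up}, this vanishes when $K\to\infty$ and then $n,A\to\infty$.

\emph{The stationary state.} Fix $s<t$. Proposition~\ref{p:approx} applies to $\ou$ by \eqref{e:down}. Since $\mu_N\leqslant0$, the argument above gives
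\begin{equation}\label{e:statup}
\lim_{N\to\infty}\PP\big(h_N(t,x)>H^1_{s,t}[0](x)+3\ve\big)=0\;.
\end{equation}
For the lower bound we use the Lyapunov estimate. Since $N\sqrt\delta=2^{-1/2}$, Proposition~\ref{p:unif} together with the inequalities of Jensen and Markov yields
\begin{equation}\label{e:tight}
\sup_y\PP\big(\mu_N(y)<-A\big)\leqslant Ce^{-cA}\;,\qquad A\geqslant0\;.
\end{equation}
Enumerate the chains with $x_0,\dots,x_{n-1}$ rational. Let $y_N$ be the starting point of the first one that attains $\Lambda^{n,K}[\mL_N^1,-A]$ up to an error $\ve$, where $-A$ denotes the constant profile. Then $y_N$ depends only on $\mL_N^1$ at times in $[s,t]$, so it is independent of $\mu_N$. By \eqref{e:tight}, outside an event of probability $Ce^{-cA}$ we have $\mu_N(y_N)\geqslant-A$, and therefore
\[
\Lambda_N^{n,K}\geqslant\Lambda^{n,K}[\mL_N^1,-A]-\ve\;.
\]
We let $N$, $n$ and $K$ tend to infinity in this order. From \eqref{e:low} and Lemma~\ref{l:disc} we obtain
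\begin{equation}\label{e:statlow}
\limsup_{N\to\infty}\PP\big(h_N(t,x)<H^1_{s,t}[-A](x)-3\ve\big)\leqslant Ce^{-cA}\;.
\end{equation}
By Proposition~\ref{p:forget}, both $H^1_{s,t}[0](x)$ and $H^1_{s,t}[-A](x)$ converge almost surely to $\oH(t,x)$ as $s\to-\infty$. It remains to let $s\to-\infty$ and then $A\to\infty$ in \eqref{e:statup} and \eqref{e:statlow}.
\end{proof}

\subsection{Two-sided comparison with the cut-off process}

\begin{proof}[Proof of Proposition~\ref{p:approx}]
\emph{Laplace asymptotics.} Let $\Lambda_0=\mu_N$ and
\[
\Lambda_{k+1}(y')=\min\Big\{0\,,\ \sup_{|y|\leqslant K}\big[\Lambda_k(y)+\mL_N^b(t_k,y;t_{k+1},y')\big]\Big\}\;.
\]
Unwinding the recursion gives $\Lambda_n(x)=\Lambda_N^{n,K}$. The intervals $I_y=2N^2y+I$ with $|y|\leqslant K$ are contained in $B$, and $B$ is covered by at most $4N^2K+2$ of them. Hence the integral of a non-negative function over $B$ agrees with the supremum of its integrals over the $I_y$ up to a factor $4N^2K+2$.

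Let $\omega_N$ be the largest oscillation of the functions $\mL_N^b(t_k,\cdot\,;t_{k+1},\cdot)$, $k<n$, over squares of side $1/(2N^2)$ in $[-K,K+1]^2$. By Theorem~\ref{t:wu}, $\omega_N\to0$ in probability. By induction, for $k\geqslant1$, $|y|\leqslant K$ and $z\in I_y$,
\[
\big|N^{-1}\log w_k(z)-\Lambda_k(y)\big|\leqslant k\big(\omega_N+N^{-1}\log(4N^2K+2)\big)\;.
\]
(If $w_0=0$ almost everywhere, both terms on the left are $-\infty$ and we read their difference as zero.) Thus, for fixed $n$ and $K$,
\begin{equation}\label{e:laplace}
N^{-1}\log w_n(X)-\Lambda_N^{n,K}\to0\qquad\text{in probability.}
\end{equation}

\emph{The lower bound.} Let $Y=\max_{k<n}Y_B(T_k,T_{k+1})$ and $m=N^{-3/\alpha}$, so that $g(m)(T_n-T_0)\leqslant C(t-s)$. We claim that
\begin{equation}\label{e:sandlow}
u_{T_k}\geqslant\kappa_kw_k\;,\qquad\kappa_k=\frac mY\,e^{-g(m)(T_k-T_0)}\;.
\end{equation}
This holds for $k=0$ because $m/Y\leqslant1$. Since $w_k\leqslant1_B$, the linear evolution of $\kappa_kw_k$ stays below $m$ on $[T_k,T_{k+1}]$. So if the claim holds for $k$, then \eqref{e:lin} gives $u_{T_{k+1}}\geqslant\kappa_{k+1}\Phi_{T_k,T_{k+1}}[w_k]\geqslant\kappa_{k+1}w_{k+1}$. Note that the factor $m/Y$ is lost only once, and not at every step.

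To bound $Y$, assume that $\tau\leqslant1$ and set $T=2N^3\tau$ and $\eta=T^{-1/3}$. We cover $B$ by at most $CK\tau^{-2/3}$ intervals $J$ of length $T^{2/3}$. With $\tY$ the version of $Y$ for $a=1/24$,
\[
Y_B(T_k,T_{k+1})\leqslant e^{|\delta|T}\sum_J\tY_J(T_k,T_{k+1})\;,\qquad\eta|\delta|T\leqslant|b|\;.
\]
By Lemma~\ref{l:frac} with $q=1$ and the subadditivity of $v\mapsto v^\eta$, we have $\EE[Y^\eta]\leqslant Ce^{|b|}nK\tau^{-2/3}$ for large $N$, with $C$ independent of $n$. Since $\eta N=(2\tau)^{-1/3}$,
\[
\limsup_{N\to\infty}\PP\big(Y>e^{\ve N/2}\big)\leqslant Ce^{|b|}nK\tau^{-2/3}\exp\big(-\tfrac\ve2(2\tau)^{-1/3}\big)\;.
\]
The right-hand side vanishes as $n\to\infty$. Together with \eqref{e:laplace} and \eqref{e:sandlow}, this proves \eqref{e:low}.

\emph{The upper bound.} Consider the event
\[
E_N=\big\{u(T_k,z)\leqslant N(1+(z-X)^2)\ \text{ for all }z\in\RR\text{ and }0\leqslant k\leqslant n\big\}\;.
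\]
We use the hypothesis for $k=0$ and \eqref{e:down} for $k\geqslant1$. A union bound over unit intervals then gives $\PP(E_N^c)\leqslant Cn/N$. On $E_N$ and for large $N$ we have $u_{T_k}\leqslant N^6$ on $B$. We claim that then
\begin{equation}\label{e:sandup}
u_{T_k}\leqslant N^6w_k+e_k\;,\qquad e_k=\sum_{j=0}^k\Phi_{T_j,T_k}[1_{B^c}u_{T_j}]\;.
\end{equation}
This is clear for $k=0$, and outside $B$ for every $k$. If it holds for $k$, then on $B$
\[
u_{T_{k+1}}\leqslant\min\big\{N^6,\ N^6\Phi_{T_k,T_{k+1}}[w_k]+\Phi_{T_k,T_{k+1}}[e_k]\big\}\leqslant N^6w_{k+1}+e_{k+1}\;.
\]
Since $X\in B$, on $E_N$ the error is bounded by
\[
e_n(X)\leqslant Ne^{|b|(t-s)N}\sum_{j<n}\int_{|z-X|\geqslant2N^2(K-|x|)}\big(1+(z-X)^2\big)\,\tZ(T_j,z;T_n,X)\ud z\;.
\]
We apply the second bound of Lemma~\ref{l:frac} with $\eta=1/N$ and $T=T_n-T_j$, for a value of $q$ that depends only on $n$ and $t-s$. For large $N$, Markov's inequality gives
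\[
\PP\big(E_N\cap\{e_n(X)>e^{-AN}\}\big)\leqslant Ce^Ae^{-c(K-|x|)^2}\;,
\]
with constants that do not depend on $N$ or $K$. Together with \eqref{e:laplace} and \eqref{e:sandup}, this proves \eqref{e:up}.
\end{proof}

\subsection{Critical exponents}

\begin{proof}[Proof of Corollary~\ref{c:exp}]
\emph{The height.} We apply Theorem~\ref{t:main} with $N=(2\delta)^{-1/2}$ in the first case, and with $b=0$ and $N=(t/2)^{1/3}$ in the second. The limits are $\oH(0,0)$ and $H^0_{0,1}[0](0)$. By Proposition~\ref{p:unif} and \eqref{e:down}, the rescaled heights have a uniformly bounded exponential moment, so their means and variances converge. By Proposition~\ref{p:forget} the limits are strictly negative and not constant.

\emph{Upper bounds on the density.} The bound $\EE[g(\ou(0,0))]\leqslant\delta$ is part of Theorem~\ref{t:crit}. At $a=1/24$ we apply Proposition~\ref{p:flux} to $t\mapsto U_{-2,t}$. Proposition~\ref{p:unif} gives $-\EE\log U_{-2,t}(0)\leqslant Ct^{1/3}$ for large $t$. The function $\EE[g(U_{-2,t}(0))]=\EE[g(U_{-2-t,0}(0))]$ is non-increasing in $t$, so it is at most $Ct^{-2/3}$. It dominates $\EE[g(u(t+2,0))]$.

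\emph{The lower bound on the density.} For $\varrho>0$, say that $\ou_s$ has \emph{depth at most} $\varrho$ if $\ou_s\geqslant e^{-\varrho}$ on $I$. By comparison we may bound $\ou$ from below using the flow for $a=1/24$. From \eqref{e:lin} with $m=1$,
\[
\inf_I\ou_0\geqslant e^{-g(1)}\,\frac{\min_{x,y\in I}\tZ(-1,y;0,x)}{\tY_I(-1,0)}\int_I(\ou_{-1}\wedge1)\ud y\;.
\]
By Proposition~\ref{p:unif}, $\ou_0$ therefore has depth at most $C\delta^{-1/2}$ with probability at least $1/2$.

Next, there are $M\geqslant2$ and $c_0>0$ such that for all large $T$ the event
\[
\Big\{\min_{x,y\in I}\tZ(s,y;s+T,x)\geqslant e^{2T^{1/3}}\Big\}\cap\Big\{\tY_I(s,s+T)\leqslant T^{-1/\alpha}e^{MT^{1/3}}\Big\}
\]
has probability at least $c_0$. Indeed, the probability of the first event is bounded away from zero by Theorem~\ref{t:wu}, since the Tracy--Widom law has full support. The second fails with probability at most $Ce^{-M}$ by Lemma~\ref{l:frac}.

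Suppose that this event occurs and that $\ou_s$ has depth at most $\varrho=MT^{1/3}$. We apply \eqref{e:lin} with $\varphi=e^{-\varrho}1_I$ and $m=T^{-1/\alpha}$, noting that $g(m)T\leqslant T^{1/3}$ for large $T$. It follows that $\ou_{s+T}$ has depth at most $(1-1/M)\varrho$. These events are independent on consecutive time intervals. Starting from $\varrho=C\delta^{-1/2}$, at most $C(1+\log(1/\delta))$ steps of deterministic length bring the depth below a constant $\varrho_0$. By stationarity, $\PP(\ou(0,0)\geqslant e^{-\varrho_0})\geqslant c\delta^C$, and the claim follows because $g(e^{-\varrho_0})>0$.
\end{proof}

\section{The directed landscape with a wall}\label{s:dl}

We recall what we need about $\mL$ from \cite[Sections 10, 12 and 13]{DOV}.
\begin{enumerate}
\item It is continuous on $\{s<t\}$, and its restrictions to time intervals with disjoint interiors are independent. For $s<r<t$ it satisfies
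\[
\mL(s,y;t,x)=\max_z\{\mL(s,y;r,z)+\mL(r,z;t,x)\}\;.
\]
In particular, length is additive under concatenation of paths.
\item Its law is invariant under space-time translations, and $\tau^{-1/3}\mL(\tau s,\tau^{2/3}y;\tau t,\tau^{2/3}x)$ has the law of $\mL$. The variable $\mL(0,0;1,0)$ is GUE Tracy--Widom, and by \cite{Joh} the variable $\sup_y\mL(0,y;1,0)$ is a positive multiple of a GOE Tracy--Widom variable.
\item Almost surely, any two points $(s,y)$ and $(t,x)$ with $s<t$ are joined by a geodesic, that is, a continuous path of length $\mL(s,y;t,x)$. For fixed endpoints it is almost surely unique.
\item There is a random variable $\mathfrak c$ with finite moments of all orders such that, for all $s<t$ and $x,y\in\RR$,
\begin{equation}\label{e:shape}
\Big|\mL(s,y;t,x)+\frac{(x-y)^2}{t-s}\Big|\leqslant\mathfrak c\,(t-s)^{1/4}\big(1+|s|+|t|+|x|+|y|\big)\;.
\end{equation}
This is a weakened form of \cite[Corollary 10.7]{DOV}.
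\end{enumerate}
The geodesics of $\mL^b$ do not depend on $b$. Let
\[
D(s,y;\tau)=0\vee\sup\big\{\mL^b(s,y;r,z)\colon s<r\leqslant s+\tau\,,\ z\in\RR\big\}\;.
\]
Maximising over $z$ in \eqref{e:shape} shows that $D(s,y;\tau)$ is integrable, and that almost surely it tends to zero as $\tau\downarrow0$, locally uniformly in $(s,y)$. For every path $\gamma$ of finite length, additivity gives
\begin{equation}\label{e:dip}
\ell^b(\gamma;r,t)\geqslant\ell^b(\gamma;s,t)-D(s,\gamma(s);\tau)\;,\qquad s\leqslant r\leqslant(s+\tau)\wedge t\;.
\end{equation}

\subsection{Discretisation}

\begin{lemma}\label{l:disc}
Fix $b$, $s<t$, $x$ and a profile $h$, and let $H=H^b_{s,t}[h](x)$. Then $H$ is a finite random variable. There exist random $K_0<\infty$ and $\ve_n\to0$ such that almost surely, for all $n$,
\[
\Lambda^{n,K}[\mL^b,h]\leqslant H+\ve_n\quad\text{for all }K\;,\qquad\Lambda^{n,K}[\mL^b,h]\geqslant H\quad\text{for all }K\geqslant K_0\;.
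\]
\end{lemma}

\begin{proof}
We call the minimum in \eqref{e:H} the value of a path, and the minimum in \eqref{e:Lambda} the value of a chain. Given a chain, join the points $(t_k,x_k)$ by geodesics. The resulting path satisfies $\ell^b(\gamma;t_k,t)=S_k$. By \eqref{e:dip}, and since $h\leqslant0$, its value is at least that of the chain minus
\[
D_{n,K}=\sup\{D(r,y;\tau)\colon r\in[s,t]\,,\ |y|\leqslant K\}\;.
\]
Hence $\Lambda^{n,K}[\mL^b,h]\leqslant H+D_{n,K}$, and in particular $-\infty<H\leqslant0$. Conversely, sampling a path at the times $t_k$ gives a sequence with $S_k\geqslant\ell^b(\gamma;t_k,t)$, whose value is at least that of the path.

If any sequence $x_0,\dots,x_n=x$ has value at least $H-1$, then $\mL^b(t_k,x_k;t,x)\geqslant S_k\geqslant H-1$ for all $k<n$. By \eqref{e:shape} this forces $|x_k|\leqslant K_0$, for some $K_0$ that does not depend on $n$. Thus for $K\geqslant K_0$ we have $H\leqslant\Lambda^{n,K}[\mL^b,h]=\Lambda^{n,K_0}[\mL^b,h]$. Since $\Lambda^{n,K}$ is non-decreasing in $K$, we may take $\ve_n=D_{n,K_0}$. Finally, $H=\lim_n\lim_K\Lambda^{n,K}[\mL^b,h]$ is measurable.
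\end{proof}

Call a path \emph{polygonal} if it is a concatenation of finitely many geodesics between points with rational coordinates. There are countably many such paths. For $h\equiv0$ the supremum in \eqref{e:Lambda} may be restricted to rational chains. The proof above therefore shows that for every integer $k\geqslant1$
\begin{equation}\label{e:poly}
H^b_{-k,0}[0](0)=\sup\Big\{\inf_{-k\leqslant r\leqslant0}\ell^b(\gamma;r,0)\colon\gamma\text{ polygonal on }[-k,0]\,,\ \gamma(0)=0\Big\}\;.
\end{equation}

\subsection{Loss of memory}

For $b=1$ the limiting evolution forgets the height from which it started. The proof is a restart argument, of the kind used for supercritical oriented percolation \cite{Dur}.

\begin{proposition}\label{p:forget}
For fixed $(t,x)$ and $A\geqslant0$, almost surely $H^1_{s,t}[-A](x)\to\oH(t,x)$ as $s\to-\infty$. Moreover, each of $\oH(0,0)$ and $H^0_{0,1}[0](0)$ lies almost surely in $(-\infty,0)$, and exceeds $-\ve$ with positive probability for every $\ve>0$.
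\end{proposition}

\begin{proof}
We may assume that $(t,x)=(0,0)$.

\emph{Paths of diverging length.} By scaling, there is an integer $T$ with $\EE[\mL^1(0,0;T,0)]>0$. The \emph{ray} ending at $(s,y)$ is the concatenation of the geodesics through the points $(s-kT,y)$, $k\geqslant0$. The lengths of its pieces are i.i.d.\ with positive mean, and the variables $D(s-kT,y;T)$ are i.i.d.\ and integrable. By \eqref{e:dip} and the law of large numbers, along the ray $\ell^1(\gamma;r,s)$ is bounded from below and tends to $+\infty$ as $r\to-\infty$, almost surely.

Let $\Gamma$ be the countable family of paths that consist of a ray followed by a polygonal path ending at $(0,0)$. Set
\[
G=\sup_{\gamma\in\Gamma}\ \inf_{r\leqslant0}\ell^1(\gamma;r,0)>-\infty\;,\qquad H_\infty=\lim_{s\to-\infty}H^1_{s,0}[0](0)\;,
\]
where the limit exists by monotonicity. Every $\gamma\in\Gamma$ has $\ell^1(\gamma;s,0)\geqslant A$ for all sufficiently negative $s$. Therefore
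\begin{gather*}
G\leqslant\liminf_{s\to-\infty}H^1_{s,0}[-A](0)\leqslant\limsup_{s\to-\infty}H^1_{s,0}[-A](0)\leqslant H_\infty\;,\\
G\leqslant\oH(0,0)\leqslant H_\infty\;.
\end{gather*}
For the convergence it remains to show that $G\geqslant H_\infty$.

\emph{The probability that $G>-\ve$ is positive.} For $b\geqslant0$ and small rational $\tau$, the event
\begin{equation}\label{e:block}
\big\{\mL^b(-\tau,0;0,0)\geqslant\tau^{1/3}\big\}\cap\big\{D(-\tau,0;\tau)\leqslant\ve/2\big\}
\end{equation}
has positive probability. Indeed, the probability of the first event is bounded from below by scaling, and that of the second tends to one. Choose $j$ such that, with positive probability, the ray ending at $(-j\tau,0)$ satisfies $\inf_r\ell^1(\gamma;r,-j\tau)\geqslant-j\tau^{1/3}$. By independence, with positive probability this happens together with the translates of \eqref{e:block} to the $j$ blocks of $[-j\tau,0]$. In that case $G\geqslant-\ve/2$ by \eqref{e:dip}. The same blocks, with $b=0$ and $\tau=1/j$, show that $\PP(H^0_{0,1}[0](0)>-\ve)>0$.

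\emph{Restarting.} Let $\mG_k$ be generated by the restriction of $\mL$ to times in $[-k,0]$, and let $\kappa\in\RR$. On the event $\{H^1_{-k,0}[0](0)>\kappa\}$, formula \eqref{e:poly} lets us select, in a $\mG_k$-measurable way, a polygonal path on $[-k,0]$ with $\inf_r\ell^1(\gamma;r,0)>\kappa$. If we precede it by a path from the family $\Gamma$ based at its starting point, we obtain a path in $\Gamma$. The landscape before time $-k$ is independent of $\mG_k$, so on this event
\[
\PP(G>\kappa-\ve\mid\mG_k)\geqslant\PP(G>-\ve)>0\;.
\]
On $\{H_\infty>\kappa\}$ this holds for every $k$. By L\'evy's zero-one law the left-hand side converges to the indicator of $\{G>\kappa-\ve\}$. Hence $G>\kappa-\ve$ almost surely on $\{H_\infty>\kappa\}$. Taking $\kappa$ and $\ve$ rational gives $G\geqslant H_\infty$.

\emph{Strict negativity.} Both $\oH(0,0)$ and $H^0_{-1,0}[0](0)$ are at most $Q_j=\sup_y\mL^1(-1/j,y;0,0)$, for every $j\geqslant1$. By scaling, $\PP(Q_j<0)$ converges to a positive limit. So the event that $Q_j<0$ for infinitely many $j$ has positive probability. This event is independent of the restriction of $\mL$ to times in $[-1,-\tau]$, for every $\tau\in(0,1)$. By continuity these restrictions determine $\mL$ on $[-1,0]$. The event is thus independent of itself and has probability one.
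\end{proof}

\section{Bounds on the stochastic flows}\label{s:flows}

\subsection{Construction of the nonlinear flow}\label{s:constr}

We first collect standard facts on the Green's function. Write $\widehat Z(s,y;t,x)=Z(s,y;t,x)/p_{t-s}(x-y)$.

\begin{lemma}\label{l:green}
There is a continuous and strictly positive version of $Z$ with the following properties.
\begin{enumerate}
\item Almost surely $Z(s,y;t,x)=\int Z(s,y;r,z)Z(r,z;t,x)\ud z$ for all $s<r<t$ and all $x,y$. The kernel $Z(s,\cdot\,;t,\cdot)$ depends only on the noise in $[s,t]$.
\item The law of $Z$ is invariant under space-time translations and under the time reversal $Z(s,y;t,x)\mapsto Z(-t,x;-s,y)$. The variable $\widehat Z(s,y;t,x)$ has mean one, and its law depends only on $t-s$.
\item For $T,q\geqslant1$ there is $C$ such that for all $K\geqslant1$
\[
\sup_{0<t\leqslant T}\EE\big[\widehat Z(0,0;t,0)^{-q}\big]\leqslant C\;,\qquad\EE\Big[\sup_{0\leqslant s<t\leqslant T}\ \sup_{|x|,|y|\leqslant K}\widehat Z(s,y;t,x)^q\Big]\leqslant CK^C\;.
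\]
\end{enumerate}
\end{lemma}

\begin{proof}
In the white case this is contained in \cite[Sections 2 and 3]{AJRS}. For smooth noise, $\widehat Z$ is the average of $\exp(\int_s^tW(\mathrm{d}r,\beta_r)-\frac12\sigma^2(t-s))$ over a Brownian bridge $\beta$ from $(s,y)$ to $(t,x)$, where $\sigma^2$ is the spatial covariance at zero. Given $\beta$, the stochastic integral is centred Gaussian with variance $\sigma^2(t-s)$. This gives the symmetries and, by Jensen's inequality, all positive and negative moments. Realise all bridges from a single standard one by scaling and linear interpolation. Then $\widehat Z$ and $1/\widehat Z$ are H\"older continuous in every $L^q(\PP)$ as functions of $(s,y,t,x)$, with constants polynomial in $K$. Kolmogorov's criterion gives continuity, positivity and the last bound. The composition rule follows from the Markov property of the bridge, and holds for all arguments at once by continuity.
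\end{proof}

By the Borel--Cantelli lemma, almost surely $\widehat Z$ grows at most polynomially in $(x,y)$, locally uniformly in time. Hence $\Phi_{s,t}$ preserves $\mX$, with bounds that are locally uniform in $s\leqslant t$. Splitting $\RR^d$ into unit cubes and using the Gaussian decay of $p_t$, we also obtain for bounded $B$ and all $T,q\geqslant1$ that
\begin{equation}\label{e:sup}
\EE\big[Y_B(0,T)^q\big]<\infty\;,\qquad\EE\Big[\sup_{1\leqslant r\leqslant2}\ \sup_{x\in I}Z(0,y;r,x)\Big]\leqslant Ce^{-c|y|^2}\;.
\end{equation}

\begin{proof}[Proof of Lemma~\ref{l:flow}]
We work in the class of measurable $u$ with $0\leqslant u_t\leqslant\Phi_{s,t}[\varphi]$, which contains every non-negative solution to \eqref{e:duh}. Let $F$ be continuous and of polynomial growth, and let $L\geqslant0$. Then \eqref{e:duh} with $F$ in place of $f$ is equivalent to
\begin{equation}\label{e:picard}
u_t=e^{-L(t-s)}\Phi_{s,t}[\varphi]+\int_s^te^{-L(t-r)}\Phi_{r,t}[Lu_r-F(u_r)]\ud r\;,\qquad t\geqslant s\;.
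\end{equation}
Indeed, by the composition rule both say that, for all $t$ and $x$, the function $r\mapsto\Phi_{r,t}[u_r](x)$ starts from $\Phi_{s,t}[\varphi](x)$ and is absolutely continuous on $[s,t]$, with derivative $-\Phi_{r,t}[F(u_r)](x)$.

\emph{Truncated equations.} Take for $F$ the function $f_n(v)=vg(v\wedge n)$, and let $L$ exceed its Lipschitz constant. Then $v\mapsto Lv-f_n(v)$ is non-decreasing, $L$-Lipschitz and vanishes at zero. So the right-hand side of \eqref{e:picard} is an order-preserving map of our class into itself. Its $k$-th iterates from any two starting points differ by at most $(L(t-s))^k\Phi_{s,t}[\varphi]/k!$. It therefore has a unique fixed point $u^n$, and every subsolution in the class lies below $u^n$.

It follows that $u^n$ is non-decreasing in $\varphi$ and $a$, and non-increasing in $n$. Under the hypothesis of \eqref{e:lin}, the function $e^{-g(m)(r-s)}\Phi_{s,r}[\varphi]$ solves \eqref{e:picard} with $F(v)=g(m)v$ and is bounded by $m$ on $[s,t]$. It is thus a subsolution there for every $f_n$.

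\emph{Removing the truncation.} By dominated convergence, $u=\lim_nu^n$ solves \eqref{e:duh}. It inherits measurability, comparison and \eqref{e:lin}. Any other non-negative solution $u'$ is a subsolution for every $f_n$, so $u'\leqslant u$. But then $f(u')\leqslant f(u)$, and \eqref{e:duh} gives $u'\geqslant u$. This proves uniqueness. Uniqueness implies the flow property, and also that $\Psi_{s,t}$ is continuous along monotone sequences that converge in $\mX$ pointwise.

\emph{The maximal solution.} By this continuity, $U_{s,t}$ is the increasing limit of $\Psi_{s,t}[M]$ for constants $M\uparrow\infty$. Let $\rho(t)=\EE[\Psi_{0,t}[M](0)]$. We take expectations in \eqref{e:duh} and use $f(v)\geqslant cv^{1+\alpha}-c$ together with Jensen's inequality. This gives
\[
\rho'\leqslant a\rho-c\rho^{1+\alpha}+c\;,
\]
so that $\rho(t)\leqslant C$ for $t\geqslant1$, uniformly in $M$. Now \eqref{e:down} follows from $U_{s,t}\leqslant\Phi_{t-1,t}[U_{s,t-1}]$, independence and \eqref{e:sup}. In particular $U_{s,s+2}\in\mX$ almost surely, and $U_{s,t}=\Psi_{s+2,t}[U_{s,s+2}]$ by monotone continuity. The flow property shows that $U_{s,t}$ decreases as $s$ decreases. Its limit is a solution, again by monotone continuity, and is adapted and stationary by construction.
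\end{proof}

\subsection{Fractional moments of the critical linear flow}

We return to the white case, and write $\tPhi$ and $\tY$ for $\Phi$ and $Y$ at $a=1/24$. The kernel of $\tPhi$ is $\tZ$. The tail estimates \cite[Theorem 1.1]{CG1} and \cite[Theorem 1.11]{CG2} imply that
\[
\PP\big(|\log\tZ(0,0;T,0)|\geqslant rT^{1/3}\big)\leqslant Ce^{-cr^{3/2}}\;,\qquad T\geqslant1\;,\quad r\geqslant0\;.
\]
By Lemma~\ref{l:green}, $\tZ(0,y;T,x)$ has the law of $e^{-(x-y)^2/(2T)}\tZ(0,0;T,0)$. Hence, for $T\geqslant1$ and $|\eta|\leqslant qT^{-1/3}$,
\begin{equation}\label{e:point}
c(q)\leqslant e^{\eta(x-y)^2/(2T)}\,\EE\big[\tZ(0,y;T,x)^\eta\big]\leqslant C(q)\;.
\end{equation}
All the linear estimates that we need follow from \eqref{e:point}. To pass from points to intervals we attach an independent time slab, a device familiar from last passage percolation \cite{BSS}.

\begin{lemma}\label{l:frac}
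For every $q\geqslant1$ there exist $T_0(q)$ and $c,C>0$ such that the following hold for $T\geqslant T_0(q)$ and $q^{-1}\leqslant\eta T^{1/3}\leqslant q$.
\begin{enumerate}
\item For every $x$ we have $\EE\big[\tPhi_{0,T}[1_{[x,x+1]}](x)^{-\eta}\big]\leqslant C$.
\item For every $K\geqslant0$,
\[
\EE\Big[\Big(\int_{|y|\geqslant KT^{2/3}}(1+y^2)\,\tZ(0,y;T,0)\ud y\Big)^\eta\Big]\leqslant Ce^{-cK^2}\;.
\]
\item For every interval $J$ of length at most $T^{2/3}$ we have $\EE\big[\tY_J(0,T)^\eta\big]\leqslant C$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $2\eta\leqslant1$, and we use repeatedly that $T^\eta\leqslant C$. The first bound follows from Jensen's inequality and \eqref{e:point}. For the others, let $v$ and $\xi$ be independent non-negative random functions, with $v$ integrable and vanishing outside a deterministic set $J$. For $\theta\in(0,1]$, concavity gives
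\begin{equation}\label{e:glue}
\EE\big[\langle v,\xi\rangle^\theta\,\big|\,v\big]\geqslant\langle v,1\rangle^\theta\,\inf_{y\in J}\EE\big[\xi(y)^\theta\big]\;.
\end{equation}

\emph{The second bound.} For an integer $j$, let $z_j=jT^{2/3}$ and $J_j=[z_j,z_{j+1}]$. We apply \eqref{e:glue} to $v(y)=1_{J_j}(y)\tZ(0,y;T,0)$ and $\xi(y)=\tZ(-T,z_j;0,y)$. By \eqref{e:point}, $\EE[\xi(y)^\eta]\geqslant c$ on $J_j$, and by the composition rule $\langle v,\xi\rangle\leqslant\tZ(-T,z_j;T,0)$. Using \eqref{e:point} once more,
\[
\EE\Big[\Big(\int_{J_j}\tZ(0,y;T,0)\ud y\Big)^\eta\Big]\leqslant Ce^{-\eta z_j^2/(4T)}\leqslant Ce^{-j^2/(4q)}\;.
\]
On $J_j$ we have $(1+y^2)^\eta\leqslant C(1+j^2)$. It remains to sum over $|j|\geqslant K-1$, using the subadditivity of the $\eta$-th power.

\emph{The third bound.} Let $v_r=\tPhi_{0,r}[1_J]$ and $M_r=\langle v_r,1\rangle$. We first control the mass at time $2T$. Fix $z\in J$ and apply \eqref{e:glue} with $\theta=2\eta$ to
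\[
v(y)=1_J(y)\int\tZ(0,y;2T,x)\ud x\;,\qquad\xi(y)=\tZ(-T,z;0,y)\;.
\]
By time reversal and the second bound, with $(3T,2\eta,3q)$ in place of $(T,\eta,q)$ and $K=0$, we obtain
\[
\EE\big[M_{2T}^{2\eta}\big]\leqslant C\,\EE\Big[\Big(\int\tZ(-T,z;2T,x)\ud x\Big)^{2\eta}\Big]\leqslant C\;.
\]
Next, let $k\in[0,T]$ be an integer and take $v=v_k$ and $\xi(y)=\int\tZ(k,y;2T,x)\ud x$, which is independent of $\mF_k$. Restricting this integral to $[y,y+1]$ and using \eqref{e:point} gives $\EE[\xi(y)^\eta]\geqslant c$ for all $y$. So \eqref{e:glue} yields $M_k^\eta\leqslant C\,\EE[M_{2T}^\eta\mid\mF_k]$. By Doob's $L^2$ inequality, $M^*=\max_{k\leqslant T}M_k$ satisfies $\EE[(M^*)^{2\eta}]\leqslant C$.

Finally we pass from the mass to the supremum. For $r\in[k+1,k+2]$,
\[
\|v_r\|_\infty\leqslant M_kQ_k\;,\qquad Q_k=\frac1{M_k}\int v_k(y)\sup_{k+1\leqslant r'\leqslant k+2}\ \sup_{x\in\RR}\tZ(k,y;r',x)\ud y\;.
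\]
Therefore
\[
\tY_J(0,T)\leqslant\tY_J(0,1)+M^*\sum_{k\leqslant T}Q_k\;.
\]
By \eqref{e:sup} and independence, $\EE[Q_k]\leqslant C$ and $\EE[\tY_J(0,1)]\leqslant C(1+|J|)\leqslant CT$. The inequalities of Cauchy--Schwarz and Jensen now give
\[
\EE\big[\tY_J(0,T)^\eta\big]\leqslant(CT)^\eta+\EE\big[(M^*)^{2\eta}\big]^{1/2}(CT)^\eta\leqslant C\;.\qedhere
\]
\end{proof}

\end{document}
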